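\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\clos}{\operatorname{clos}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dm}{\,\mathrm dm}

\begin{document}

\title[Non-stable power bounded operators]{Existence of hyperinvariant subspaces for non-stable power bounded operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a nonscalar power bounded operator $T$ on a Hilbert space, or on a reflexive Banach space, has a nontrivial hyperinvariant subspace unless both $T^n$ and $T^{*n}$ tend strongly to zero. If $T^{*n}$ tends strongly to zero and $T^n$ does not, the subspace is the closure of the range of $\varphi(T)$ for a function $\varphi$ with absolutely summable Taylor coefficients; no rate of convergence is assumed. For absolutely continuous polynomially bounded operators on a Hilbert space, a singular inner function can be used instead. Also, every polynomially bounded operator on an arbitrary Banach space whose spectrum contains the unit circle is shown to have a nontrivial invariant subspace.
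\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ be a complex Banach space, and let $\mathcal L(\X)$ be the algebra of bounded linear operators on it. Subspaces are assumed closed, and a subspace other than $\{0\}$ and $\X$ is \emph{nontrivial}. For $T\in\mathcal L(\X)$ we write $\{T\}'$ for the set of operators commuting with $T$. A subspace is \emph{hyperinvariant} for $T$ if every member of $\{T\}'$ maps it into itself. An operator is \emph{nonscalar} if it is not a multiple of the identity.

The operator $T$ is \emph{power bounded} if its powers have uniformly bounded norms. It is \emph{polynomially bounded} if $\|p(T)\|\le M\max_{|z|\le1}|p(z)|$ for some $M$ and all polynomials $p$; Hilbert space contractions are the basic example. We call $T$ \emph{stable} if $\|T^ny\|\to0$ for all $y\in\X$. A power bounded operator $T$ is \emph{of class} $C_{00}$ if $T$ and $T^*$ are both stable. It is \emph{of class} $C_{10}$ if $T^*$ is stable and $\|T^ny\|\not\to0$ for every $y\ne0$.

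Suppose that $T$ is a nonscalar power bounded operator on a Hilbert space. Sz.-Nagy and Foias proved that $T$ has a nontrivial hyperinvariant subspace if neither $T$ nor $T^*$ is stable \cite[Theorem II.5.4]{snf}; for reflexive spaces see \cite{cf}, \cite{atz}. The case where exactly one of them is stable has remained open, even for contractions and even for invariant subspaces. See \cite[Ch.~XII]{beau}, \cite{k16}, and the recent account in \cite[Sec.~2]{k26}.

Esterle \cite{est} settled this case for dissymmetric weighted shifts by finding a singular inner function $\theta$ such that $\theta(T)$ has nondense range. Using \cite{est} and \cite{kel}, Gamal' \cite[Theorems 4.7 and 4.9]{g19} extended the method to operators satisfying $XT=UX$, where $U$ is an absolutely continuous (a.c.) unitary operator and $X$ has dense range. Her main hypothesis is that
\begin{equation}\label{gamal}
\sum_{n\ge0}\Bigl|\widehat{\frac1\theta}(n)\Bigr|\,\|T^{*n}X^*g\|<\infty
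\end{equation}
for some $g\ne0$ and some singular inner $\theta$. This gives a hyperinvariant subspace when $T$ is polynomially bounded and the numbers $\|T^{*n}X^*g\|$ are square summable. If $T$ is only power bounded, $\theta$ has to satisfy an additional condition, and her criterion asks for decay faster than any power of $n$ \cite[Corollaries 4.8 and 4.10]{g19}. Later she treated certain extensions of the unilateral shift \cite{g25} and non-stable subnormal contractions \cite{g26}. In another direction, if $T$ is polynomially bounded on a Banach space and its spectrum contains the unit circle, then $T^*$ has a nontrivial invariant subspace \cite{am}; for contractions this is the theorem of \cite{bcp}.

\subsection{Main results}

We show that no rate of decay is needed, and so settle the remaining case (Theorem~\ref{T:main}).

\smallskip
\emph{Every nonscalar power bounded operator on a reflexive Banach space which is not of class $C_{00}$ has a nontrivial hyperinvariant subspace.}
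\smallskip

The class $C_{00}$ has to be excluded, in view of the recently announced nonzero quasinilpotent Hilbert space operator without nontrivial hyperinvariant subspaces \cite{oai} (see also \cite{mt}). That example is not used below.

For polynomially bounded operators we prove that \eqref{gamal} can be satisfied whenever $\|T^{*n}X^*g\|\to0$, which is also necessary (Theorem~\ref{T:poly}). For power bounded operators we obtain the conclusion of \cite[Theorem 4.9]{g19} under the same minimal assumption, on any Banach space (Theorem~\ref{T:power}). An operator of class $C_{10}$ has a whole chain of hyperinvariant subspaces with zero intersection (Corollaries~\ref{C:chain} and~\ref{C:seq}).

On a nonreflexive space, the adjoint of a nonscalar, non-stable power bounded operator always has a nontrivial hyperinvariant subspace. For the operator itself we prove the following (Theorem~\ref{T:banach}).

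\smallskip
\emph{Every non-stable polynomially bounded operator on a Banach space of dimension at least two has a nontrivial invariant subspace.}
\smallskip

This allows one to replace $T^*$ by $T$ in the theorem of \cite{am}, a problem discussed in \cite{liu}. We do not know whether power boundedness suffices in the last statement; see Remark~\ref{R:open}.

Several ideas are borrowed. A vector in $\ker\theta(T^*)$ is obtained as the difference of two solutions of one equation, as in \cite{est} and \cite{g19}. Our products are of Riesz type. Correction by high powers of the variable on nested sets is familiar from the theory of thin sets (see, for example, \cite{est94}), and smoothing a singular function by an outer factor is as in \cite{tw}. The main new ingredients are Theorems~\ref{T:inner} and~\ref{T:key}. Both rest on the fact that the substitution $z\mapsto z^N$ preserves the $\ell^1$ norm of the coefficients, while moving them to where a given weight is small.

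\subsection{Notations and auxiliary facts}

We write $\D$ for the open unit disc, $\T$ for its boundary, $m$ for normalized arc length on $\T$, and $\chi(\zeta)=\zeta$. The value of $x\in\X^*$ at $y\in\X$ is $\langle y,x\rangle$.

The Wiener algebra $A(\T)$ has the norm $\|f\|_A=\sum_{n\in\Z}|\widehat f(n)|$. Its subalgebra $A^+(\T)$ consists of the functions with $\widehat f(n)=0$ for $n<0$; they are regarded as analytic functions in $\D$. For $f\in A(\T)$ and $N\ge1$ put
$$Qf=\sum_{n\le0}\widehat f(n)\chi^n,\qquad f_{[N]}(\zeta)=f(\zeta^N).$$
Then $\|f_{[N]}\|_A=\|f\|_A$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{C1}
\|f\|_A\le\|f\|_\infty+2\|f'\|_\infty\qquad\text{for } f\in C^1(\T),
\end{equation}
the derivative being taken along the circle. If $T$ is power bounded and $\varphi\in A^+(\T)$, then $\varphi(T)=\sum_{n\ge0}\widehat\varphi(n)T^n$. For $\varphi$ analytic in $\D$ and $|\xi|\le1$ put $\varphi_\xi(z)=\varphi(\xi z)$.

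For a finite positive measure $\mu$ on $\T$ let
$$H[\mu](z)=\int_\T\frac{\zeta+z}{\zeta-z}\,\mathrm d\mu(\zeta)=\widehat\mu(0)+2\sum_{n\ge1}\widehat\mu(n)z^n,\qquad z\in\D.$$
A \emph{singular inner function} is a function $\theta=\exp(-H[\mu_\theta])$ with $\mu_\theta\neq0$ singular. For $t\ge0$ put $\theta^t=\exp(-tH[\mu_\theta])$.

\subsection{Bounded trajectories}

A \emph{bounded trajectory} of an operator $R$ is a bounded sequence $\{x_n\}_{n\in\Z}$ with $Rx_n=x_{n+1}$ for all $n$. It is \emph{vanishing} if $\|x_n\|\to0$ as $n\to+\infty$. The vectors which occur in vanishing bounded trajectories of $R$ form a linear manifold, denoted by $\mathcal V(R)$. If $XT=UX$ with $U$ unitary, then $\{X^*U^{*n}g\}_{n\in\Z}$ is a bounded trajectory of $T^*$. On Banach spaces, trajectories replace the unitary asymptote. The next two lemmas are known (see \cite{atz}, \cite[Ch.~XII]{beau}); we include the short proofs.

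\begin{lemma}\label{L:traj}
Suppose that $T\in\mathcal L(\X)$ is power bounded and $\|T^ny\|\not\to0$. Then $T^*$ has a bounded trajectory $\{x_n\}$ with $\langle y,x_0\rangle\ne0$.
\end{lemma}

\begin{proof}
Power boundedness gives $c=\inf_{N\ge0}\|T^Ny\|>0$. Take unit vectors $w_N\in\X^*$ with $\langle T^Ny,w_N\rangle\ge c$. Let $x_n$ be the weak-$*$ limit of $T^{*(N+n)}w_N$ along a fixed free ultrafilter in $N$. Then $\{x_n\}$ is a bounded trajectory, and $\langle y,x_0\rangle\ge c$.
\end{proof}

\begin{lemma}\label{L:two}
Suppose that $T\in\mathcal L(\X)$ is nonscalar, and that $T$ and $T^*$ have nonzero bounded trajectories $\{y_n\}$ and $\{x_n\}$. Then $T$ has a nontrivial hyperinvariant subspace.
\end{lemma}

\begin{proof}
For $f\in A(\T)$ put $Y_1f=\sum\widehat f(n)y_n$ and $Y_2f=\sum\widehat f(n)x_n$. If $C\in\{T\}'$, then $\langle Cy_k,x_n\rangle=\langle Cy_0,x_{n+k}\rangle$ for all $k,n\in\Z$. Hence
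$$\langle CY_1f_1,Y_2f_2\rangle=\langle Cy_0,Y_2(f_1f_2)\rangle .$$
The closed ideals $I_i=\{f: Y_i(fg)=0\text{ for all }g\in A(\T)\}$ are proper, so their zero sets $E_i$ are nonempty. If there are distinct points $\lambda_i\in E_i$, we can find $f_1,f_2$ supported in disjoint neighbourhoods of these points with $Y_if_i\ne0$. Then the nonzero hyperinvariant subspace $\clos\{T\}'Y_1f_1$ is annihilated by $Y_2f_2$. Otherwise $E_1=E_2=\{\lambda\}$. Points are sets of spectral synthesis for $A(\T)$ \cite[Ch.~VIII]{katz}, so $\chi-\lambda\in I_1$. Thus $Ty_n=\lambda y_n$ for all $n$, and we take $\ker(T-\lambda I)$.
\end{proof}

Sec.~2 contains the two function-theoretic constructions. The first is applied in Sec.~3 to polynomially bounded operators on a Hilbert space. The second is applied in Sec.~4 to power bounded operators. Sec.~5 deals with polynomially bounded operators on arbitrary Banach spaces.

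\section{Two constructions for weighted shifts}

A \emph{weight} is a nonincreasing function $v\colon\Z\to(0,1]$ such that $v(n)=1$ for $n\le0$ and $v(n)\to0$ as $n\to+\infty$. Let $\ell^1_v$ be the Banach space of formal series $f=\sum_{n\in\Z}\widehat f(n)\chi^n$ with
$$\|f\|_v=\sum_{n\in\Z}|\widehat f(n)|v(n)<\infty .$$
A function analytic in $\D$ is identified with its Taylor series. For $f\in A(\T)$ we have $\|Qf\|_A\le\|f\|_v\le\|f\|_A$. The shift $f\mapsto\chi f$ is a contraction on $\ell^1_v$. Therefore $\varphi f=\sum_{k\ge0}\widehat\varphi(k)\chi^kf$ is defined for $\varphi\in A^+(\T)$ and $f\in\ell^1_v$, and
\begin{equation}\label{module}
\|\varphi f\|_v\le\|\varphi\|_A\|f\|_v .
\end{equation}
For $f\in A(\T)$ this is the pointwise product.

\begin{lemma}\label{L:high}
Let $v$ be a weight.
\begin{enumerate}[\upshape(i)]
\item If a bounded sequence in $A^+(\T)$ converges coefficientwise to a function $f\in A^+(\T)$, then it converges to $f$ in $\ell^1_v$.
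\item If $f,G\in A(\T)$, then $fG_{[N]}\to\widehat G(0)f$ coefficientwise as $N\to\infty$.
\item If $f\in A(\T)$, $G\in A^+(\T)$ and $G(0)=0$, then $\|fG_{[N]}\|_v\to0$ as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $v(n)\to0$. In (ii), the $n$th coefficient of the difference is $\sum_{k\ne0}\widehat G(k)\widehat f(n-kN)$. In (iii), the norm is at most $\sum_{n\in\Z}\sum_{k\ge1}|\widehat f(n)||\widehat G(k)|v(n+kN)$. Both sums tend to $0$ by dominated convergence.
\end{proof}

The next theorem is an $\ell^1$ version of the $\ell^2$ estimate in \cite[Theorem 5.7]{est}.

\begin{theorem}\label{T:inner}
Suppose that $v$ is a weight, $c>0$ and $0<\varepsilon<e^c-1$. Then there exists a singular inner function $\theta$ such that $m(\supp\mu_\theta)=0$ and $\|1/\theta-e^c\|_v\le\varepsilon$.
\end{theorem}

\begin{proof}
Fix a closed half-circle $I$ and a smooth function $K\ge0$ on $\T$ which vanishes off $I$ and has $\widehat K(0)=1$. Put $w_0=c$ and $E_0=\T$. Given $0\le w_j\in A(\T)$ vanishing off a closed set $E_j$, put
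$$w_{j+1}=w_jK_{[N]},\qquad E_{j+1}=\{\zeta\in E_j:\ \zeta^N\in I\},$$
with $N$ to be chosen. Write $h_j=H[w_jm]\in A^+(\T)$.

Let $N\to\infty$. Then $m(E_{j+1})\to m(E_j)/2$ by Fej\'er's lemma. Also $\|h_{j+1}\|_A\le2\|w_j\|_A\|K\|_A$, and $h_{j+1}\to h_j$ coefficientwise by Lemma~\ref{L:high}(ii). So $\exp h_{j+1}$ stays bounded in $A^+(\T)$ and tends to $\exp h_j$ coefficientwise. By Lemma~\ref{L:high}(i), we can fix $N$ such that
$$\|\exp h_{j+1}-\exp h_j\|_v\le2^{-j-1}\varepsilon,\qquad m(E_{j+1})\le\tfrac23m(E_j).$$

The functions $\exp h_j$ converge in $\ell^1_v$ to some $u$ with $\|u-e^c\|_v\le\varepsilon$. In particular, $\int w_j\dm=h_j(0)\to\log\widehat u(0)>0$. A subsequence of the measures $w_jm$ therefore has a nonzero weak-$*$ limit $\mu$, carried by the closed null set $\bigcap_jE_j$. Along this subsequence $h_j\to H[\mu]$ coefficientwise. Thus $u=1/\theta$ for $\theta=\exp(-H[\mu])$.
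\end{proof}

An inner function cannot be applied to a general power bounded operator, so we need a construction inside $A^+(\T)$. The following lemma provides one step of it. It is essential that $M$ does not depend on $\eta$.

\begin{lemma}\label{L:step}
For $1<b<a$ there is a constant $M=M(a,b)\ge1$ with the following property. For all $0<\delta<1$ and $\eta>0$ there exist $\Phi\in A^+(\T)$ and $F,\rho\in A(\T)$ such that
\begin{gather*}
\Phi(0)=1,\qquad\|\Phi\|_A\le M\delta^{-a},\qquad\|QF-1\|_A\le\delta,\\
\Phi F=\rho F,\qquad\|\rho\|_A(1+\|F\|_A)^b\le\eta .
\end{gather*}
\end{lemma}

\begin{proof}
Fix $1<q<2$ with $bq^6\le a$. Fix nonnegative smooth functions $\kappa,k_1,k_2$ on $\mathbb R$ such that $\int k_1=\int k_2=2\pi$ and
\begin{itemize}
\item $\supp k_1\subset[-1,1]$ and $k_1\le\pi q$;
\item $\kappa=1$ on $[-1,1]$ and $\supp\kappa\subset[-q,q]$;
\item $k_2\ge\pi/q^2$ on $[-q,q]$ and $\supp k_2\subset[-2,2]$.
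\end{itemize}
For $0<s<1$ and $|t|\le\pi$ put $\kappa_s(e^{it})=\kappa(t/s)$ and $k_{j,s}(e^{it})=s^{-1}k_j(t/s)$, $j=1,2$. The functions $h_j=H[k_{j,s}m]$ are smooth in $\clos\D$, $h_j(0)=1$, and $\re h_j=k_{j,s}$ on $\T$. Below, $C_0,C_1,C_2$ depend only on $q,k_1,k_2$. We claim that
\begin{equation}\label{hprime}
|h_j'(\zeta)|\le C_0s^{-2}\quad\text{and}\quad|1-\zeta|^2|h_j'(\zeta)|\le C_0,\qquad\zeta\in\T.
\end{equation}
Indeed, $|\widehat{k_{j,s}}(n)|=O((1+ns)^{-3})$ uniformly in $s$ and $n\geq0$. This gives the first inequality, and also the second one when $|1-\zeta|\le4s$. If $|1-\zeta|>4s$, then $|\xi-\zeta|\ge|1-\zeta|/2$ for $\xi\in\supp k_{j,s}$, and
$$|h_j'(\zeta)|=\Bigl|\int_\T\frac{2\xi}{(\xi-\zeta)^2}\,k_{j,s}(\xi)\dm(\xi)\Bigr|\le\frac8{|1-\zeta|^2}.$$

Put $\psi=(1-\chi)^2$. Since $\re h_j\ge0$, it follows from \eqref{C1} and \eqref{hprime} that, for all $\lambda\ge0$ and all $s$,
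\begin{equation}\label{uniform}
\|\psi e^{-\lambda h_j}\|_A\le C_1(1+\lambda),\qquad\|\psi e^{-\lambda\overline{h_j}}\|_A\le C_1(1+\lambda).
\end{equation}
Take $C_2\ge1$ such that $C_1(1+\lambda)\le C_2e^{(1-1/q)\lambda}$ for all $\lambda\ge0$. Put $L=q\log(C_2/\delta)$, $L'=bq^4L$, and
$$F=e^{-L}\psi\bigl(e^{Lh_1}-e^{-L\overline{h_1}}\bigr),\qquad\Phi=\psi e^{L'(1-h_2)},\qquad\rho=\kappa_s\Phi .$$

The function $e^{-L}\psi e^{Lh_1}$ is analytic and equals $1$ at the origin. Hence \eqref{uniform} gives
$$\|QF-1\|_A\le C_1(1+L)e^{-L}\le C_2e^{-L/q}=\delta .$$
Next, $\Phi(0)=1$ and
$$\|\Phi\|_A\le C_1(1+L')e^{L'}\le C_2e^{qL'}=C_2(C_2/\delta)^{bq^6}\le C_2^{1+a}\delta^{-a}.$$
So we take $M=C_2^{1+a}$. At the points of $\T$ where $k_{1,s}=0$ we have $h_1=-\overline{h_1}$, and so $F=0$. At all other points $\kappa_s=1$. Thus $\Phi F=\rho F$.

All this holds for every $s$. Finally, $\re h_1\le\pi q/s$ on $\T$, and $\re h_2\ge\pi/(q^2s)$ on $\supp\kappa_s$. By \eqref{C1} and \eqref{hprime} there is $C_3$, independent of $s$, such that
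$$1+\|F\|_A\le C_3s^{-2}e^{\pi qL/s},\qquad\|\rho\|_A\le C_3s^{-2}e^{-\pi bq^2L/s}.$$
Since $q^2>q$, the product $\|\rho\|_A(1+\|F\|_A)^b$ tends to $0$ as $s\to0$.
\end{proof}

\begin{theorem}\label{T:key}
Suppose that $v$ is a weight and $0<\varepsilon<1$. Then there exist $\varphi\in A^+(\T)$ and $f\in\ell^1_v$ such that
$$\varphi f=0,\qquad\|\varphi-1\|_v\le\varepsilon,\qquad\|f-1\|_v\le\varepsilon .$$
\end{theorem}

\begin{proof}
Fix numbers $a_0>a_1>\dots>1$, and put
$$M_j=M(a_j,a_{j+1}),\qquad\varepsilon_j=2^{-j-2}\varepsilon,\qquad\eta_j=2^{-j}\varepsilon_j^{a_j}/M_j .$$
Starting from $\varphi_0=f_0=r_0=1$, we construct $\varphi_j\in A^+(\T)$ and $f_j,r_j\in A(\T)$ such that
\begin{align}
&\varphi_jf_j=r_jf_j,&&j\ge0,\label{i}\\
&\|r_j\|_A(1+\|f_j\|_A)^{a_j}\le\eta_j,&&j\ge1,\label{ii}\\
&\|f_{j+1}-f_j\|_v\le2\varepsilon_j,\quad\|\varphi_{j+1}-\varphi_j\|_v\le\varepsilon_j,&&j\ge0,\label{iii}\\
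&\|\varphi_{j+1}-\varphi_j\|_A\le2^{-j},&&j\ge1.\label{iv}
\end{align}

Suppose that $\varphi_j,f_j,r_j$ are given, and put $\beta=1+\|f_j\|_A$. Take $\Phi,F,\rho$ from Lemma~\ref{L:step} with
$$a=a_j,\qquad b=a_{j+1},\qquad\delta=\frac{\varepsilon_j}\beta,\qquad\eta=\frac{\eta_{j+1}}{2(1+\|r_j\|_A)\beta^b}.$$
For a large integer $N$ put $g=r_j\cdot(\Phi-1)_{[N]}$ and
$$\varphi_{j+1}=\varphi_j+g-Qg,\qquad f_{j+1}=f_jF_{[N]},\qquad r_{j+1}=r_j\rho_{[N]}-Qg .$$
Then $\varphi_{j+1}\in A^+(\T)$. By Lemma~\ref{L:high}(iii), $\|Qg\|_A\le\|g\|_v\to0$ as $N\to\infty$. We check the four conditions in turn.

By \eqref{i} and the equality $\Phi F=\rho F$,
$$(\varphi_j+g)f_{j+1}=r_jf_j\cdot(\Phi F)_{[N]}=r_j\rho_{[N]}f_{j+1}.$$
Subtracting $(Qg)f_{j+1}$, we get \eqref{i} for $j+1$.

Since $1+\|f_{j+1}\|_A\le\beta(1+\|F\|_A)$, we have
$$\|r_{j+1}\|_A(1+\|f_{j+1}\|_A)^b\le\tfrac12\eta_{j+1}+\|Qg\|_A\,\beta^b(1+\|F\|_A)^b .$$
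So \eqref{ii} holds for $j+1$ if $N$ is large.

Write
$$f_{j+1}-f_j=f_j\cdot(QF-1)_{[N]}+f_j\cdot(F-QF)_{[N]} .$$
The first summand has norm at most $\beta\delta=\varepsilon_j$ in $A(\T)$. The second tends to $0$ in $\ell^1_v$ by Lemma~\ref{L:high}(iii). Also $\|\varphi_{j+1}-\varphi_j\|_v\le\|g\|_v$. So \eqref{iii} holds if $N$ is large.

Finally, for $j\ge1$ and every $N$, \eqref{ii} gives
$$\|\varphi_{j+1}-\varphi_j\|_A\le\|r_j\|_A\|\Phi\|_A\le\|r_j\|_A\,M_j\beta^{a_j}\varepsilon_j^{-a_j}\le2^{-j}.$$
This completes the induction.

By \eqref{iii} and \eqref{iv}, $\varphi_j\to\varphi$ in $A^+(\T)$ and $f_j\to f$ in $\ell^1_v$, and both limits lie within $\varepsilon$ of $1$ in $\ell^1_v$. By \eqref{module}, $\varphi_jf_j\to\varphi f$ in $\ell^1_v$. On the other hand, $\|\varphi_jf_j\|_v\le\|r_j\|_A\|f_j\|_A\le\eta_j\to0$. Thus $\varphi f=0$.
\end{proof}

\begin{remark}
If $v(n)^{1/n}\to1$ as $n\to+\infty$, which can be arranged by enlarging $v$, then $\varphi$ has a singular inner factor. Indeed, write $f=f_++f_-$, where $f_-$ is the part with negative frequencies. Then $f_+$ is analytic in $\D$, and $\varphi f_+=-\varphi f_-\in A^+(\T)$. If $\varphi$ had no singular factor, $f_+$ would belong to the Smirnov class and have bounded boundary values $-f_-$. This would force $f=0$.
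\end{remark}

\section{Polynomially bounded operators intertwined with a.c.\ unitaries}

In this section $\mathcal H$ and $\mathcal K$ are separable Hilbert spaces, and $T^*$ is the Hilbert space adjoint. A polynomially bounded operator $T\in\mathcal L(\mathcal H)$ is a.c.\ exactly when it has a weak-$*$ continuous $H^\infty$-functional calculus. In that case $T^*$ is also a.c., and $\varphi(T)^*=\widetilde\varphi(T^*)$, where $\widetilde\varphi(z)=\overline{\varphi(\overline z)}$ \cite{k16}. A transformation intertwining two such operators also intertwines their $H^\infty$-functions.

\begin{theorem}\label{T:poly}
Suppose that $T\in\mathcal L(\mathcal H)$ is an a.c.\ polynomially bounded operator, $U\in\mathcal L(\mathcal K)$ is an a.c.\ unitary operator, $X\colon\mathcal H\to\mathcal K$ is bounded, and $XT=UX$. Suppose that $g\in\mathcal K$, $x=X^*g\ne0$ and $\|T^{*n}x\|\to0$. Then for every $\varepsilon>0$ there exists a singular inner function $\theta$ such that $m(\supp\mu_\theta)=0$, \eqref{gamal} holds, and
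$$\dist\bigl(x,\ker\theta_\xi(T^*)\bigr)\le\varepsilon\qquad\text{for every }\xi\in\T .$$
If $\varepsilon<\|x\|$, then $(\ker\theta_\xi(T^*))^\perp$ is a nontrivial hyperinvariant subspace of $T$ for every $\xi\in\T$.
\end{theorem}

\begin{proof}
We may assume that $\|X\|\|g\|\le1$. Then $\|T^{*n}x\|=\|X^*U^{*n}g\|\le1$, so there is a weight $v$ with $\|T^{*n}x\|\le v(n)$ for $n\ge0$. Take $c>1$ with $2e^{-c}\le\varepsilon$. By Theorem~\ref{T:inner}, there is $\theta$ with $m(\supp\mu_\theta)=0$ and $\|1/\theta-e^c\|_v\le1$. In particular, \eqref{gamal} holds.

Fix $\xi\in\T$, and for $0<r\le1$ put
$$u_r=\sum_{n\ge0}\widehat{\frac1\theta}(n)(r\xi)^nT^{*n}x .$$
Then $\|u_1-e^cx\|\le1$, and $\theta_{r\xi}(T^*)u_r=x$ for $r<1$. As $r\to1$, we have $u_r\to u_1$ in norm, and $\theta_{r\xi}(T^*)\to\theta_\xi(T^*)$ boundedly in the weak operator topology. Hence $\theta_\xi(T^*)u_1=x$.

The operator $\theta_\xi(U^*)$ is unitary. So $u'=X^*\theta_\xi(U^*)^{-1}g$ satisfies $\|u'\|\le1$ and $\theta_\xi(T^*)u'=x$. Therefore $e^{-c}(u_1-u')$ belongs to $\ker\theta_\xi(T^*)$, and its distance from $x$ is at most $2e^{-c}$. If $\varepsilon<\|x\|$, the kernel is nonzero. It is not $\mathcal H$, because $x$ is in the range of $\theta_\xi(T^*)$.
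\end{proof}

Quasianalytic contractions are of class $C_{10}$ \cite{k16}. So the quasianalytic operator constructed in \cite[Sec.~5]{g19} does satisfy the hypothesis of \cite[Theorem 4.7]{g19}, a point left open there.

\begin{corollary}\label{C:chain}
Suppose that $T\in\mathcal L(\mathcal H)$ is an a.c.\ polynomially bounded operator of class $C_{10}$, and $\mathcal H\neq\{0\}$. Then there exists a singular inner function $\theta$ such that the hyperinvariant subspaces $\mathcal M_t=\clos\theta^t(T)\mathcal H$, $t\ge0$, are strictly decreasing, and $\bigcap_t\mathcal M_t=\{0\}$.
\end{corollary}

\begin{proof}
The unitary asymptote of $T$ gives an a.c.\ unitary $U\in\mathcal L(\mathcal K)$ and an injective $X$ with $XT=UX$ \cite{k89}, \cite{k16}. Since $X^*\mathcal K$ is dense, it contains a sequence of nonzero vectors $x_k$ all of whose tails are dense in $\mathcal H$. Take singular inner functions $\vartheta_k$ with $\dist(x_k,\ker\vartheta_k(T^*))\le1/k$. Choose $t_k>0$ with $\sum t_k\mu_{\vartheta_k}(\T)<\infty$, and put $\vartheta=\prod\vartheta_k^{t_k}$ and $\theta=\widetilde\vartheta$. Since $\vartheta_k$ divides $\vartheta^{1/t_k}$, the union of the subspaces $\ker\vartheta^t(T^*)=\mathcal M_t^\perp$ is dense. So $\bigcap_t\mathcal M_t=\{0\}$.

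The transformation $X\theta^t(T)=\theta^t(U)X$ is injective, so $\mathcal M_t\ne\{0\}$. If $\mathcal M_t=\mathcal M_{t+d}$ for some $d>0$, then repeated application of $\theta^d(T)$ gives $\mathcal M_t=\mathcal M_{t+nd}$ for all $n$. Then $\mathcal M_t=\{0\}$, a contradiction.
\end{proof}

\section{Existence of hyperinvariant subspaces for power bounded operators}

Let $R$ be an operator on a Banach space, and let $\{x_n\}$ be a vanishing bounded trajectory of $R$. There are $c\ge1$ and a weight $v$ such that $\|x_n\|\le cv(n)$ for all $n$; finitely many trajectories admit a common choice of $c$ and $v$. For $\xi\in\T$ and $f\in\ell^1_v$ put
$$Y_\xi f=\sum_{n\in\Z}\widehat f(n)\xi^nx_n .$$
Then $\|Y_\xi\|\le c$, $Y_\xi1=x_0$, and $Y_\xi(\chi f)=\xi RY_\xi f$. Consequently,
\begin{equation}\label{inter}
Y_\xi(\varphi f)=\sum_{k\ge0}\widehat\varphi(k)\xi^kR^kY_\xi f,\qquad\varphi\in A^+(\T),\ f\in\ell^1_v .
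\end{equation}

\begin{theorem}\label{T:power}
Suppose that $R$ is a power bounded operator on a Banach space, $\mathcal E\subset\mathcal V(R)$ is a finite set, and $\varepsilon>0$. Then there exists $\varphi\in A^+(\T)$ such that
$$\dist\bigl(x,\ker\varphi_\xi(R)\bigr)\le\varepsilon\quad\text{and}\quad\|\varphi_\xi(R)x-x\|\le\varepsilon$$
for all $x\in\mathcal E$ and $\xi\in\T$.
\end{theorem}

\begin{proof}
We may assume that $\varepsilon<1$. For each $x\in\mathcal E$ choose a vanishing bounded trajectory with $x_0=x$, and let $c$ and $v$ be common to them. Take $\varphi$ and $f$ from Theorem~\ref{T:key} with $\varepsilon/c$ in place of $\varepsilon$. By \eqref{inter}, $\varphi_\xi(R)Y_\xi f=0$ and $\varphi_\xi(R)x=Y_\xi\varphi$. Both $Y_\xi f$ and $Y_\xi\varphi$ lie within $\varepsilon$ of $Y_\xi1=x$.
\end{proof}

\begin{corollary}\label{C:range}
Suppose that $T\in\mathcal L(\X)$ is power bounded and $\mathcal V(T^*)\ne\{0\}$. Then there exists $\varphi\in A^+(\T)$ such that, for every $\xi\in\T$, $\clos\varphi_\xi(T)\X$ and $\ker\varphi_\xi(T^*)$ are nontrivial hyperinvariant subspaces of $T$ and $T^*$, respectively.
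\end{corollary}

\begin{proof}
Take $0\ne x\in\mathcal V(T^*)$ and $0<\varepsilon<\|x\|$ in Theorem~\ref{T:power}. The operator $\varphi_\xi(T)^*=\varphi_\xi(T^*)$ is then nonzero and not injective.
\end{proof}

\begin{theorem}\label{T:main}
Suppose that $T\in\mathcal L(\X)$ is a nonscalar power bounded operator.
\begin{enumerate}[\upshape(i)]
\item If $T$ is not stable and $T^*$ is stable, then $\clos\varphi(T)\X$ is a nontrivial hyperinvariant subspace of $T$ for some $\varphi\in A^+(\T)$.
\item If $T$ is not stable, then $T^*$ has a nontrivial hyperinvariant subspace.
\item If $\X$ is reflexive and $T$ is not of class $C_{00}$, then $T$ has a nontrivial hyperinvariant subspace.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $T$ is not stable. By Lemma~\ref{L:traj}, $T^*$ has a nonzero bounded trajectory. If $T^*$ is stable, this trajectory is vanishing, and Corollary~\ref{C:range} gives (i) and (ii). If $T^*$ is not stable, then $T^{**}$ also has a nonzero bounded trajectory, and (ii) follows from Lemma~\ref{L:two} applied to $T^*$.

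On a reflexive space, passing to annihilators is a bijection between the hyperinvariant subspaces of $T$ and those of $T^*$. So (iii) follows from (ii) applied to $T$ or to $T^*$.
\end{proof}

\begin{corollary}\label{C:seq}
Suppose that $\X\ne\{0\}$ is separable and reflexive, and $T\in\mathcal L(\X)$ is a power bounded operator of class $C_{10}$. Then $T$ has a decreasing sequence of nonzero hyperinvariant subspaces with zero intersection.
\end{corollary}

\begin{proof}
By Lemma~\ref{L:traj}, $\mathcal V(T^*)$ separates the points of $\X$, so it is dense in $\X^*$. Choose in it a sequence of nonzero vectors $z_k$, $k\ge1$, all of whose tails are dense. Put $\psi_0=1$. Suppose that $\psi_{k-1}\in A^+(\T)$ and $z=\psi_{k-1}(T^*)z_1\ne0$. Then $z\in\mathcal V(T^*)$. Apply Theorem~\ref{T:power} to $\{z,z_k\}$ with $\varepsilon<\min(1/k,\|z\|)$, and put $\psi_k=\varphi\psi_{k-1}$. Then $\psi_k(T^*)z_1\ne0$ and $\dist(z_k,\ker\psi_k(T^*))\le1/k$. The subspaces $\clos\psi_k(T)\X$ have the required properties.
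\end{proof}

The same argument needs only one bounded orbit in place of power boundedness.

\begin{theorem}\label{T:local}
Suppose that $T\in\mathcal L(\X)$, $y\in\X$, $\sup_{n\ge0}\|T^ny\|<\infty$, and $\langle y,x\rangle\ne0$ for some $x\in\mathcal V(T^*)$. Then $T$ has a nontrivial hyperinvariant subspace.
\end{theorem}

\begin{proof}
Define $c$, $v$ and $Y=Y_1$ from a vanishing bounded trajectory of $T^*$ with $x_0=x$. Take $\varphi$ and $f$ from Theorem~\ref{T:key} with $c\varepsilon\|y\|<|\langle y,x\rangle|$. Then $\langle y,Yf\rangle\ne0$ and $\langle y,Y\varphi\rangle\ne0$. Put $y'=\sum_{k\ge0}\widehat\varphi(k)T^ky$. Since $\langle y',x\rangle=\langle y,Y\varphi\rangle$, we have $y'\ne0$. For $C\in\{T\}'$, \eqref{inter} gives
$$\langle Cy',Yf\rangle=\sum_{k\ge0}\widehat\varphi(k)\langle Cy,T^{*k}Yf\rangle=\langle Cy,Y(\varphi f)\rangle=0 .$$
Thus $\clos\{T\}'y'$ is a nontrivial hyperinvariant subspace.
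\end{proof}

\section{Polynomially bounded operators on arbitrary Banach spaces}

In Lemmas~\ref{L:J} and~\ref{L:u} we suppose, aiming at a contradiction, that $\dim\X\ge2$ and that $T\in\mathcal L(\X)$ is a non-stable polynomially bounded operator \emph{with no nontrivial invariant subspace}. Passing to the equivalent norm $\sup\{\|p(T)y\|:\|p\|_\infty\le1\}$, we may assume that $\|p(T)\|\le\|p\|_\infty$ for all polynomials $p$. Let $B$ be the closed unit ball of $\X$, and let $L^p=L^p(\T,m)$.

\begin{lemma}\label{L:J}
There exist a bounded linear map $J\colon\X\to L^1$ and a set $\tau$ with $m(\tau)>0$ such that $JTy=\chi Jy$ for all $y$, and the set $\{Jy\ne0\}$ equals $\tau$ up to a null set for every $y\ne0$.
\end{lemma}

\begin{proof}
Take a nonzero bounded trajectory $\{x_n\}$ of $T^*$ with $\|x_n\|\le1$. If $p$ is a trigonometric polynomial and $\chi^Np$ is analytic, then
$$\Bigl|\sum_n\widehat p(n)\langle y,x_n\rangle\Bigr|=|\langle(\chi^Np)(T)y,x_{-N}\rangle|\le\|p\|_\infty\|y\|.$$
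So there is a complex measure $Jy$ with $\int\chi^n\,\mathrm d(Jy)=\langle y,x_n\rangle$ for all $n\in\Z$. The map $J$ is bounded and nonzero, and $JTy=\chi Jy$. For each Borel set $E$, the subspace $\{y:|Jy|(E)=0\}$ is invariant, hence equal to $\{0\}$ or $\X$. So $J$ is injective, and the measures $|Jy|$, $y\ne0$, all have the same null sets. It remains to show that they are absolutely continuous.

Suppose that $E$ is closed, $m(E)=0$ and $|Jy|(E)>0$. By Fatou's theorem \cite[Ch.~6]{hof}, some function $\varphi$ in the disc algebra vanishes exactly on $E$. The measure $J\varphi(T)y=\varphi Jy$ vanishes on $E$, so it is zero. Thus $Jy$ is carried by $E$. The same applies to every closed subset of $E$ of positive $|Jy|$-measure, so $Jy$ is carried by one point $\lambda$. Then $Ty=\lambda y$, a contradiction.
\end{proof}

Let $\mathcal C$ be the closure of $JB$ with respect to convergence in measure.

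\begin{lemma}\label{L:u}
There exists $0\ne u\in L^1$ such that $fu\in\mathcal C$ for all $f\in L^\infty$ with $\|f\|_\infty\le1$.
\end{lemma}

\begin{proof}
For $n\ge0$ let $\mathcal C_n$ be the closure of $\chi^nJB$ in $L^1$. These sets are bounded, convex and decreasing. They are invariant under multiplication by polynomials of supremum norm at most $1$, and hence (use Fej\'er means) by the unit ball of $H^\infty$. For $g\in H^\infty$ put
$$s_n(g)=\sup_{w\in\mathcal C_n}\Bigl|\int wg\dm\Bigr|=\|J^*(\chi^ng)\| .$$
If $g\ne0$, then $\{J^*(\chi^ng)\}_{n\in\Z}$ is a nonzero bounded trajectory of $T^*$. By Corollary~\ref{C:range} it is not vanishing, that is, $s_n(g)\not\to0$.

Put $G_\eta=\{g\in H^\infty:\|g\|_\infty\le1,\ \re g(0)\ge1-\eta\}$. We claim that there is $\eta>0$ such that
\begin{equation}\label{lower}
s_n(g)\ge\eta\qquad\text{for all }n\ge0\text{ and }g\in G_\eta .
\end{equation}
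Otherwise, for $k\ge1$ choose $g_k\in G_{4^{-k}}$ and $n_k$ with $s_{n_k}(g_k)<4^{-k}$. Since $\|1-g_k\|_2^2\le2\cdot4^{-k}$, the product $g=\prod g_k$ converges in $H^2$, and $g(0)\ne0$. For each $k$, $g$ is the product of $g_k$ and a function from the unit ball of $H^\infty$. So $s_n(g)\le s_n(g_k)<4^{-k}$ for $n\ge n_k$, a contradiction.

The set $G_\eta$ is convex and weak-$*$ compact. Apply the minimax theorem \cite{fan} to the bilinear function $\re\int wg\dm$ on $\mathcal C_n\times G_\eta$. By \eqref{lower}, there are $u_n\in\mathcal C_n$ with
\begin{equation}\label{un}
\re\int u_ng\dm\ge\eta/2\qquad\text{for all }g\in G_\eta .
\end{equation}
By Koml\'os' theorem \cite{kom}, a bounded sequence in $L^1$ has a subsequence whose arithmetic means converge a.e.\ to an integrable function. Replacing $u_n$ by a convex combination of the $u_k$ with $k\ge n$, we may therefore assume that $u_n\to u\in L^1$ in measure. The relations $u_n\in\mathcal C_n$ and \eqref{un} are preserved.

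Suppose that $u=0$. The functions $l_n=\log^+(4|u_n|/\eta)$ are bounded in $L^2$ and tend to $0$ in measure, so $\int l_n\dm\to0$. Let $g_n$ be the outer function with $|g_n|=e^{-l_n}$ and $g_n(0)>0$. Then $g_n\in G_\eta$ for large $n$, while $|u_ng_n|\le\eta/4$. This contradicts \eqref{un}. So $u\ne0$.

Let $p$ be a trigonometric polynomial with $\|p\|_\infty\le1$. For large $n$ the function $\chi^np$ is analytic, so $pu_n=(\chi^np)\chi^{-n}u_n\in\mathcal C_0\subset\mathcal C$. Hence $pu\in\mathcal C$. Taking for $p$ the Fej\'er means of $f$, we obtain $fu\in\mathcal C$.
\end{proof}

\begin{theorem}\label{T:banach}
Suppose that $\X$ is a Banach space, $\dim\X\ge2$, and $T\in\mathcal L(\X)$ is polynomially bounded and not stable. Then $T$ has a nontrivial invariant subspace.
\end{theorem}

\begin{proof}
Assume the contrary, and take $J$, $\tau$ and $u$ from the lemmas. We use a correction argument of Men'shov type. Since $u\in\mathcal C$, it vanishes a.e.\ off $\tau$. Choose $c>0$ such that $\sigma=\{\zeta\in\tau:|u(\zeta)|\ge c\}$ has positive measure. By Lemma~\ref{L:u}, every function which vanishes off $\sigma$ and is bounded by $\alpha$ is a limit in measure of functions $Jy$ with $\|y\|\le\alpha/c$.

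Let $f_0$ be the indicator function of a subset of $\sigma$ of measure $m(\sigma)/2$. Suppose that $f_k$ vanishes off $\sigma$ and $|f_k|\le2^{-k}$. Choose $y_k$ with $\|y_k\|\le2^{-k}/c$ such that the set $e_k=\{|f_k-Jy_k|>2^{-k-1}\}$ has measure at most $2^{-k-3}m(\sigma)$. Let $f_{k+1}$ equal $f_k-Jy_k$ on $\sigma\setminus e_k$ and $0$ elsewhere.

Put $y=\sum_{k\ge0}y_k$. Then $Jy=f_0$ a.e.\ on $\sigma\setminus\bigcup_ke_k$, and $m(\bigcup_ke_k)\le m(\sigma)/4$. So $Jy$ takes each of the values $0$ and $1$ on a subset of $\tau$ of positive measure. This contradicts Lemma~\ref{L:J}.
\end{proof}

\begin{corollary}\label{C:am}
Every polynomially bounded operator on a Banach space whose spectrum contains $\T$ has a nontrivial invariant subspace.
\end{corollary}

\begin{proof}
Ambrozie and M\"uller proved this under the additional assumption that the operator is stable \cite[Theorem B]{am}. Theorem~\ref{T:banach} covers the other case.
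\end{proof}

\begin{remark}\label{R:open}
Let $T$ be a nonscalar power bounded operator on a nonreflexive space, and suppose that neither $T$ nor $T^*$ is stable. Theorem~\ref{T:main} gives a hyperinvariant subspace of $T^*$, but it need not be weak-$*$ closed. We have not decided whether $T$ itself must have a nontrivial invariant subspace. If $T$ is polynomially bounded, it has one by Theorem~\ref{T:banach}, but we do not know whether it must have a nontrivial hyperinvariant subspace.
\end{remark}

\end{document}
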